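\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\len}{\operatorname{len}}
\newcommand{\dimH}{\dim_{\mathrm H}}

\begin{document}
\title{The minimal roughness of curves in Liouville quantum gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fan and Goswami proved that geodesics of the Liouville quantum gravity (LQG) metric have Euclidean Hausdorff dimension greater than 1. We extend this to all curves of quantum dimension one, in particular to all curves of finite LQG length, and we find the optimal bound for the former class. For every parameter $\xi>0$, the least Euclidean Hausdorff dimension of a curve of quantum (packing) dimension one is almost surely
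\[
\sup_{0<s<\xi}\ \xi s\,\frac{Q(s)-Q(\xi)}{\xi-s},
\]
where $Q$ is the background charge. This number is at least $1+c(1/\xi-Q(\xi))^4>1$ for an absolute constant $c$. We also determine the minimum under any other bound on the quantum dimension. In particular, the least quantum dimension of a curve of Euclidean dimension one is $1/(\xi Q(\xi))$, which equals $6/5$ for $\sqrt{8/3}$-LQG.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and motivation}
Let $h$ be a whole-plane Gaussian free field (GFF) and let $\xi>0$. The LQG metric $D_h^\xi$ gives a meaning to the length element $e^{\xi h}|dz|$. It was constructed as the limit of Liouville first passage percolation (LFPP), in \cite{DDDF,GM21} for subcritical $\xi$ and in \cite{DGtight,Pfe,DGuniq} for all $\xi$. Its behavior under scaling is governed by the background charge $Q(\xi)$: LFPP distances with cutoff $\varepsilon$ are of order $\varepsilon^{1-\xi Q(\xi)+o(1)}$. The function $Q$ is positive, continuous and non-increasing \cite{DGtight}, and $Q(1/\sqrt6)=5/\sqrt6$.

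The Euclidean Hausdorff dimension of LQG geodesics is not known. In the subcritical phase it is less than 2 \cite{MQ}, and Gwynne and Pfeffer gave an explicit upper bound in terms of $\xi$ and $Q$ \cite[Corollary~1.10]{GP22}. In the same phase the dimension is a deterministic constant, by Gwynne, Pfeffer and Sheffield \cite{GPS} for geodesics from a fixed point, and by Bhatia and Kavvadias \cite{BK} for all geodesic segments.

The lower bound is due to Fan and Goswami \cite{FG}. They proved that, for every $\xi>0$, all geodesics have dimension strictly greater than 1, and they note that their method gives about $1+e^{-C\xi^{-2}}$ for small $\xi$. They show that a nearly straight path can usually be shortened by a detour, and then apply a criterion of Aizenman and Burchard \cite{AB}. This argument requires the path to minimize length. The upper bound of \cite{GP22}, in contrast, uses only that a geodesic is one-dimensional for the LQG metric. We show that being one-dimensional already forces roughness, and we determine exactly how much.

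\subsection{Lower bound on the dimension of LQG geodesics and other curves}
Paths and topological notions refer to the Euclidean topology. A \emph{continuum} is a compact connected subset of $\C$ with more than one point, and $\dimH$ denotes Euclidean Hausdorff dimension. If $N(K,\delta)$ is the least number of closed $D_h^\xi$-balls of radius $\delta$ needed to cover $K$, the \emph{upper box dimension} of $K$ for $D^\xi_h$ is $\limsup_{\delta\to0}\log N(K,\delta)/\log\delta^{-1}$. By the \emph{quantum dimension} of $K$ we mean its packing dimension for $D_h^\xi$. This is the infimum of those $m$ for which $K$ is a countable union of sets of upper box dimension at most $m$.

A path of length $L<\infty$ contains at most $1+L/\delta$ points at mutual distances at least $\delta$. So every path of finite $D^\xi_h$-length, and in particular every geodesic, has quantum dimension at most 1.

\begin{theorem}\label{thm:main}
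Let $\xi>0$. Almost surely, every continuum $K$ of quantum dimension at most $1$ satisfies
\[
\dimH K\ \ge\ \Delta(\xi):=\sup_{0<s<\xi}\ \xi s\,\frac{Q(s)-Q(\xi)}{\xi-s},
\]
and equality holds for some non-constant path of quantum dimension at most $1$. Moreover, for an absolute constant $c>0$,
\[
\Delta(\xi)\ \ge\ 1+c\,\big(1/\xi-Q(\xi)\big)^4\ >\ 1 .
\]
\end{theorem}

\begin{remark}[Bounds for geodesics]
Ding and Goswami \cite{DGos} proved that
\begin{equation}\label{eq:DG}
1-\xi Q(\xi)\ge c\,\xi^{4/3}/\log\xi^{-1}\qquad\text{for small }\xi
\end{equation}
(see \cite{DGdim,GP19} for this formulation). So for small $\xi$ the bound $1+e^{-C\xi^{-2}}$ improves to $1+c\,\xi^{4/3}/\log^4\xi^{-1}$. Letting $s\uparrow\xi$ also gives the lower bound $-\xi^2Q'(\xi)$ wherever $Q$ is differentiable. We use \eqref{eq:DG} only in remarks.
\end{remark}

Theorem~\ref{thm:main} is the case $m=1$ of Theorems~\ref{thm:lower} and~\ref{thm:sharp} below. For $m\ge1$, set
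\[
\Delta(\xi,m):=\sup_{0<s<\xi}\ \frac{s\,(Q(s)-Q(\xi))}{1-s/(m\xi)} .
\]

\begin{theorem}\label{thm:lower}
Let $\xi>0$ and $m\ge1$. Almost surely, every continuum $K$ of quantum dimension at most $m$ satisfies $\dimH K\ge\Delta(\xi,m)$. Furthermore, let $\beta:=1/(m\xi)-Q(\xi)$. Then $\Delta(\xi,m)=1$ if $\beta\le0$, and $\Delta(\xi,m)\ge1+c\beta^4$ if $\beta>0$. The second case always occurs when $m=1$.
\end{theorem}

The idea is to measure the same set with a second LQG metric $D^s_h$, where $s<\xi$. A connected set cannot be too short for $D^s_h$. On the other hand, Hölder's inequality bounds its size for $D^s_h$ in terms of its size for $D^\xi_h$ and its Euclidean size. Comparisons of the lengths of one path for two parameters were used by Gwynne and Pfeffer \cite{GP19}, and recently by Cardoso-Perell\'o and Contreras-Hip \cite{CC}, to estimate $Q$.

Let $\cD_n$ be the set of closed dyadic squares of side $2^{-n}$, and let $\cD_n(K)$ consist of those which meet $K$. For a square $S$ with side $r_S$ and center $z_S$, let $h(S)$ be the average of $h$ over $\partial B(z_S,r_S)$. Put
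\[
q(s):=sQ(s),\qquad q(0):=1,\qquad w_s(S):=r_S^{\,q(s)}e^{s\,h(S)} .
\]
The weight $w_s(S)$ is the typical $D_h^s$-length needed to cross $S$. The lower bound rests on two propositions.

\begin{proposition}\label{prop:cover}
Fix $s>0$. Almost surely, the following hold for every $\eta>0$.
\begin{itemize}
\item[(a)] For every bounded $V\subset\C$ and every $\rho>0$ there are random $c_*,r_*>0$ with the following property. If $\mathcal C$ is a finite family of dyadic squares of side at most $r_*$ which covers a continuum in $V$ of diameter at least $\rho$, then $\sum_{S\in\mathcal C}r_S^{-\eta}w_s(S)\ge c_*$.
\item[(b)] If a continuum $K$ has upper box dimension less than $m$ for $D^s_h$, then
\[
\sum_{n\ge0}\ \sum_{S\in\cD_n(K)}\big(r_S^\eta w_s(S)\big)^m<\infty .
\]
\end{itemize}
\end{proposition}

\begin{proposition}\label{prop:q}
The function $q$ has the following properties.
\begin{itemize}
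\item[(a)] $q(s)<1$ for all $s>0$.
\item[(b)] $q(s)\ge1-C_0s^{4/3}$ for all $s>0$, where $C_0$ is an absolute constant.
\item[(c)] For each $\xi>0$ there is $c(\xi)>0$ such that $q(s)\le sQ(\xi)-c(\xi)(s-\xi)$ for all $s\ge\xi$.
\end{itemize}
\end{proposition}

Part (a) is in \cite{DGos,GP19} for certain ranges of $s$; see also \cite{Ang} for the non-strict inequality in the subcritical phase. Part (c) is needed only for sharpness.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We work on the event that Proposition~\ref{prop:cover} holds for $\xi$ and for all rational parameters. Let $K$ have quantum dimension at most $m$, and let $m'>m$. Write $K$ as a countable union of sets of upper box dimension less than $m'$. The metric is lower semicontinuous, so its closed balls are closed, and we may take these sets to be closed. By Baire's theorem, one of them contains $K\cap\overline B(x,\rho)$ for some $x\in K$ and $\rho>0$. The component of $x$ in this intersection is a continuum. We may therefore assume that $K$ itself has upper box dimension less than $m'$.

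Fix a rational $s\in(0,\xi)$ and $\eta>0$, and set
\[
\tau=\frac{s}{m'\xi},\qquad d=\frac{q(s)-sQ(\xi)-\eta-\eta s/\xi}{1-\tau}.
\]
Then $r_S^{-\eta}w_s(S)=(r_S^\eta w_\xi(S))^{m'\tau}\,r_S^{d(1-\tau)}$. Let $\mathcal C$ be a finite cover of $K$ by sufficiently small dyadic squares, each of which meets $K$. Proposition~\ref{prop:cover}(a) and Hölder's inequality give
\[
c_*\le\Big(\sum_{S\in\mathcal C}\big(r_S^\eta w_\xi(S)\big)^{m'}\Big)^{\tau}\Big(\sum_{S\in\mathcal C}r_S^d\Big)^{1-\tau}.
\]
By Proposition~\ref{prop:cover}(b), the first factor is bounded uniformly in $\mathcal C$. Hence $\sum_{S\in\mathcal C} r_S^d$ is bounded away from zero. As $K$ is compact, $\dimH K\ge d$. Now let $\eta\downarrow0$ and $m'\downarrow m$, and take the supremum over $s$ using the continuity of $Q$.

For the remaining assertions, write
\begin{equation}\label{eq:Delta}
\Delta(\xi,m)-1=\sup_{0<s<\xi}\ \frac{s\beta-(1-q(s))}{1-s/(m\xi)} .
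\end{equation}
If $\beta\le0$, the ratio is negative and tends to $0$ as $s\to0$, by Proposition~\ref{prop:q}(a) and (b). Suppose $\beta>0$, and take $s=(\beta/(2C_0))^3$. Since $\beta\le(1-q(\xi))/\xi\le C_0\xi^{1/3}$, we have $s\le\xi/8$. For this $s$ the ratio is at least $s\beta-C_0s^{4/3}=\beta^4/(16C_0^3)$. Finally, for $m=1$ we have $\beta=(1-q(\xi))/\xi>0$.
\end{proof}

\subsection{Sharpness of the lower bound}
It turns out that the interpolation above loses nothing.

\begin{theorem}\label{thm:sharp}
Let $\xi>0$ and $m\ge1$. Almost surely there is a non-constant path whose upper box dimension for $D_h^\xi$ is at most $m$, and whose Euclidean Hausdorff and box dimensions both equal $\Delta(\xi,m)$.
\end{theorem}

Such a path must be efficient for a whole interval of parameters at once. The next result shows that convexity is the only obstruction to this.

\begin{proposition}\label{prop:path}
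Let $p:[0,\sigma]\to\mathbb R$ be continuous and convex, with $p\ge q$ on $[0,\sigma]$. Almost surely there is a non-constant path $P$ such that, as $n\to\infty$,
\[
\sum_{S\in\cD_n(P)}e^{s\,h(S)}\le 2^{n(p(s)+o(1))}\qquad\text{for all }s\in[0,\sigma].
\]
\end{proposition}

The path is built from coarse scales to fine ones. At each place and scale it imitates a $D^s_h$-geodesic, where $s$ is chosen according to the height of the field seen there so far. The rule for choosing $s$ is modelled on Hopf's formula \cite{Hopf} for the Hamilton--Jacobi equation $\partial_tU=q(\partial_xU)$ with convex initial data.

\begin{remark}[Curves of Euclidean dimension one]
By Theorems~\ref{thm:lower} and~\ref{thm:sharp}, the least quantum dimension of a continuum with $\dimH K=1$ is exactly $1/(\xi Q(\xi))$. For $\sqrt{8/3}$-LQG, where $\xi=1/\sqrt6$, this is $6/5$. By comparison, a fixed line segment has Hausdorff dimension $5-\sqrt{13}\approx1.39$ for this metric, by the KPZ formula of \cite{GP22}.
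\end{remark}

\begin{remark}[The power $4$ cannot be lowered]
Let \eqref{eq:DG} hold on $(0,s_0]$. The function $(1-q(s))/s$ is continuous, positive and at most $1/s$. So there are arbitrarily large $\xi$ such that its minimum over $[s_0,\xi]$ is attained at $\xi$. Take such a $\xi$ and $m=1$, so that $\beta\le1/\xi$. Then only values $s\le C\beta^3\log^3\beta^{-1}$ contribute to \eqref{eq:Delta}, and hence $\Delta(\xi)\le1+C\beta^4\log^3\beta^{-1}$.
\end{remark}

\begin{remark}[The choice of quantum dimension]
Packing dimension cannot be replaced by Hausdorff dimension in the hypothesis. Let $\xi$ be subcritical, so that $D^\xi_h$ induces the Euclidean topology, and consider paths from $0$ to $1$ with the uniform distance. For each of the two metrics, the paths with $(1+\varepsilon)$-dimensional Hausdorff content less than $\varepsilon$ form an open set. This set is dense, because it contains all piecewise geodesic paths. By Baire's theorem, some path has Hausdorff dimension 1 for both metrics.
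\end{remark}

\begin{remark}[What is not proved]
For $m=1$, the path in Theorem~\ref{thm:sharp} is covered by $\delta^{-1-o(1)}$ balls of radius $\delta$. We do not show that it can be chosen to have finite length. We also do not determine the dimension of geodesics, which may exceed $\Delta(\xi)$.
\end{remark}

Section~\ref{sec:prelim} collects the facts about the metric and the field that we use. Propositions~\ref{prop:cover} and~\ref{prop:q} are proved in Sections~\ref{sec:cover} and~\ref{sec:q}. Section~\ref{sec:path} contains the proofs of Theorem~\ref{thm:sharp} and Proposition~\ref{prop:path}.

The letters $c,C$ denote positive constants whose values may vary. They are absolute in the theorems above and in Sections~\ref{sec:small} and~\ref{sec:Y}. Elsewhere they may depend on the objects that have been fixed, but never on the scale.

\section{Some properties of the LQG metric and of the field}\label{sec:prelim}

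For each $s>0$, $D^s_h$ is a lower semicontinuous length metric on $\C$ which may take the value $\infty$. Its internal metric $D_h^s(\cdot,\cdot\,;U)$ on an open set $U$ is determined by $h|_U$. Adding a constant $a$ to $h$ multiplies it by $e^{sa}$, and
\[
D^s_h(r\cdot+z,\,r\cdot+z)=D^s_{h(r\cdot+z)+Q(s)\log r}(\cdot,\cdot).
\]
Any two points at finite distance are joined by a geodesic. See \cite{DGuniq} and \cite[Propositions~1.10 and~1.12]{Pfe}. None of our results depends on the additive constant of $h$.

For an annulus $A$, the distance \emph{across} $A$ is the distance between its boundary circles. The distance \emph{around} $A$ is the infimum of the lengths of loops in $A$ which separate them. We write $h_r(z)$ for the circle average of $h$. We quote two results, in the form which they take after using translation and scale invariance.

\begin{lemma}[{\cite[Proposition~1.8]{Pfe}}]\label{lem:tail}
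Let $s>0$, let $U$ be open and connected, and let $K_1,K_2\subset U$ be disjoint continua. For each $a>0$ there is $C$ such that, for all $z\in\C$, $r>0$ and $A>1$,
\[
\P\Big[A^{-1}\le r^{-q(s)}e^{-sh_r(z)}D^s_h(rK_1+z,\,rK_2+z;\,rU+z)\le A\Big]\ge1-CA^{-a}.
\]
\end{lemma}

\begin{lemma}[{\cite[Lemma~3.1]{GM20}}]\label{lem:annuli}
Let $A_j(z)=\{x:4^{-j}<|x-z|<2\cdot4^{-j}\}$. Let $j$ range over $J$ consecutive integers. For each $j$, let $E_j$ be an event of probability at least $p>0$ which is determined by $h|_{A_j(z)}$ modulo additive constant.
\begin{itemize}
\item[(a)] The probability that no $E_j$ occurs is at most $C(p)e^{-c(p)J}$.
\item[(b)] There is an absolute $p_0<1$ such that, if $p\ge p_0$, then the probability that fewer than $J/2$ of the events occur is at most $C\,20^{-J}$.
\end{itemize}
\end{lemma}

We realize $h$ through a white noise $W$ on $\C\times\mathbb R$. Let $\chi$ be a smooth radial function supported in $B(0,1)$ with $\int\chi^2=1$. Set
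\[
\phi_{a,b}(z)=\int_{a\log2}^{b\log2}\!\int_\C e^t\chi\big(e^t(z-y)\big)\,W(dy,dt),\qquad \phi_n=\phi_{0,n}.
\]
These fields are stationary, and they are independent for disjoint ranges $(a,b)$. Also $\phi_{a,b}(2^{-a}\cdot)$ has the law of $\phi_{b-a}$, and $\operatorname{Var}\phi_n(z)=n\log2$.

Let $g$ be the smooth field defined by the same integral over $t<0$, with the value of the integrand at $z=0$ subtracted. Since
\[
\int_{\mathbb R}\big(\chi*\chi(e^tx)-1_{t<0}\big)\,dt=-\log|x|+\text{const},
\]
the field $\phi_{0,\infty}+g$ is a whole-plane GFF modulo additive constant. From now on, $h=\phi_{0,\infty}+g$.

For a fixed bounded set $V$, let $M=\sup_V|\phi_N|$ and $G=2^{-N}\sup_V|\nabla\phi_N|$. Then, for $N\ge1$ and $x\ge0$,
\begin{equation}\label{eq:gauss}
\P[M>CN+x]\le2e^{-x^2/(2N)},\qquad \P[G>C\sqrt N+x]\le Ce^{-cx^2}.
\end{equation}
Indeed, $2^{-N}\nabla\phi_N$ and $4^{-N}\nabla^2\phi_N$ have bounded variance. So by Dudley's bound, the supremum of $2^{-N}|\nabla\phi_N|$ over a square of $\cD_N$ has bounded mean. The Borell--TIS inequality and a union bound over the $O(4^N)$ squares give the second estimate. Another union bound, over their centers, gives $\E M\le CN$, and Borell--TIS then gives the first estimate. See \cite{AT} for these tools.

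Let $3S$ be the square concentric with $S$ of side $3r_S$. The \emph{arms} of $S$ are the horizontal and the vertical $5r_S\times r_S$ rectangles concentric with $S$. A \emph{crossing} of an arm is a path in it which joins its short sides.

\begin{lemma}\label{lem:squares}
Fix $s,\eta>0$ and a bounded set $V$. For every $a>0$, with probability $1-O(2^{-an})$ the following hold for all $S\in\cD_n(V)$, where $r=2^{-n}$.
\begin{itemize}
\item[(a)] $D^s_h(S,\partial(3S))\ge r^\eta w_s(S)$.
\item[(b)] Each arm of $S$ has a crossing of $D^s_h$-length at most $r^{-\eta}w_s(S)$. There is also a loop $\gamma(S)\subset3S\setminus S$ of at most this length which separates $S$ from $\infty$.
\item[(c)] $|\phi_{n'}(x)-h(S)|\le\eta n$ whenever $|x-z_S|\le6r$ and $|n'-n|\le n^{2/3}$.
\end{itemize}
In particular, for fixed $s$, almost surely for every $\eta$ and $V$ these hold for all large $n$.
\end{lemma}

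\begin{proof}
Parts (a) and (b) follow from Lemma~\ref{lem:tail} with $A=r^{-\eta/2}$ and a union bound. The loop is made from crossings of four rectangles.

For (c), the variance of $\phi_n(z_S)-h(S)$ is bounded. Indeed, the circle average of $\phi_{n,\infty}$ has variance at most $\int_{n\log2}^\infty Ce^{-t}r^{-1}dt\le C$. The circle averages of $g$ and of $\phi_n-\phi_n(z_S)$ also have bounded variance. Moreover, $\phi_{n'}(z_S)-\phi_n(z_S)$ has variance at most $n^{2/3}$. Now use Gaussian tail bounds, a union bound, and the estimate on $G$ in \eqref{eq:gauss}.
\end{proof}

The family $\cD_n$ splits into $16$ \emph{classes}, within each of which the squares $3S$ are disjoint. A path $P\subset V$ of diameter greater than $5r$ joins $S$ to $\partial(3S)$ for each $S\in\cD_n(P)$. So (a) implies
\begin{equation}\label{eq:length}
\sum_{S\in\cD_n(P)}w_s(S)\le16\,r^{-\eta}\len(P;D^s_h).
\end{equation}

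\section{Weights of coverings}\label{sec:cover}

In this section we prove Proposition~\ref{prop:cover}. We sweep across a continuum with the outer boundaries of metric balls; see \cite{BGH} for related uses of Lipschitz functions in random geometry. Write $D=D^s_h$. For a closed disk $B=\overline B(a,\rho)$, set
\[
u=D(B,\cdot),\qquad T=D(B,\partial B(a,2\rho)).
\]
Lower semicontinuity gives $T>0$. For $t\in(0,T)$, let $B_t$ be the closure of $\{u<t\}$. Let $\mathcal O_t$ be the unbounded component of $\C\setminus B_t$, and put $\Gamma_t=\partial\mathcal O_t$.

\begin{lemma}\label{lem:sweep}
The set $\Gamma_t$ is a continuum of diameter at least $2\rho$, contained in $\{\rho\le|x-a|\le2\rho\}$, on which $u\le t$. It meets every connected set that meets both $B$ and $\C\setminus\overline B(a,2\rho)$. If a loop $\gamma$ of diameter less than $\rho$ separates a point of $\Gamma_t$ from $\infty$, then
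\[
\inf_\gamma u\le t\le\sup_\gamma u .
\]
\end{lemma}

\begin{proof}
Since $D$ is a length metric, $B_t$ is connected and $B\subset B_t\subset\overline B(a,2\rho)$. By lower semicontinuity, $u\le t$ on $B_t$. The boundary of a complementary component of a planar continuum is connected. The first two assertions follow.

For the last one, note that $B_t$ and $\mathcal O_t$ are connected and have diameter greater than $\rho$. Both meet a bounded component of $\C\setminus\gamma$, so both meet $\gamma$. Finally, $u\le t$ on $B_t$ and $u\ge t$ on $\mathcal O_t$.
\end{proof}

For a small dyadic square $S$, let $I(S)=[\inf_{\gamma(S)}u,\ \sup_{\gamma(S)}u]\cap\mathbb R$. By Lemmas~\ref{lem:squares}(b) and~\ref{lem:sweep},
\begin{equation}\label{eq:interval}
|I(S)|\le r_S^{-\eta}w_s(S),\qquad\text{and}\qquad t\in I(S)\ \text{ whenever }\ \Gamma_t\cap S\neq\emptyset .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
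(a) Let $K\subset V$ be a continuum of diameter at least $\rho$. We may assume that all squares of $\mathcal C$ meet $K$. Take $B$ centered at a point of $K$, with radius $\rho/5$. Then $K$ meets every $\Gamma_t$. By \eqref{eq:interval}, the intervals $I(S)$, $S\in\mathcal C$, cover $(0,T)$, and so
\[
\sum_{S\in\mathcal C}r_S^{-\eta}w_s(S)\ge T.
\]
Now $T$ is at least the infimum of $D(x,y)$ over all $x,y$ within distance $\rho$ of $V$ with $|x-y|\ge\rho/5$. This infimum does not depend on $K$, and it is positive by compactness and lower semicontinuity.

(b) The set $K$ is connected and is covered by finitely many closed $D$-balls, so it has finite $D$-diameter. Hence the numbers $\delta(S)=D(S,\partial(3S))$ are uniformly bounded over all small squares $S$ which meet $K$.

Consider the squares of $\cD_n(K)$ in one class with $\delta(S)>2\delta$, and pick a point of $K$ in each. These points have mutual distances greater than $2\delta$. So, for some $m''<m$ and all $\delta\le1$, their number is at most $C\delta^{-m''}$. Summing over dyadic values of $\delta$ gives $\sum_{S\in\cD_n(K)}\delta(S)^m\le C$ for large $n$. By Lemma~\ref{lem:squares}(a) with $\eta/2$ in place of $\eta$, the $n$-th term of the series is then at most $C2^{-nm\eta/2}$.
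\end{proof}

\section{Bounds on the distance exponent}\label{sec:q}

This section proves Proposition~\ref{prop:q}. We begin with the two short parts. Part (a) is a length--area argument for the fields $h$ and $-h$. It is made strict by the blocking events of \cite{MQ,FG}, which are also used in \cite{CC}.

\begin{proof}[Proof of Proposition~\ref{prop:q}(a)]
We use the notation of Section~\ref{sec:cover}, with $B$ the closed unit disk. For $\varrho=4^{-j}$, let $E_j(z)$ be the event that the distance around $\{3\varrho/2<|x-z|<7\varrho/4\}$ is less than the distance across $\{\varrho<|x-z|<5\varrho/4\}$. Its probability is positive and does not depend on $j$ or $z$ \cite[Section~3]{FG}.

Let $r=2^{-n}$. Call $S\in\cD_n$ \emph{shielded} if its Euclidean distance from $B$ exceeds $4r^{1/2}$ and $E_j(z_S)$ occurs for some $j$ with $r\le4^{-j}\le r^{1/2}$. Let $\mathcal U_n$ be the set of unshielded squares which meet $\{1\le|x|\le2\}$. By Lemma~\ref{lem:annuli}(a), $\E|\mathcal U_n|\le Cr^{-2+2c}$ for some $c=c(s)>0$. So almost surely $|\mathcal U_n|\le r^{-2+c}$ for large $n$.

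For large $n$, no $\Gamma_t$ meets a shielded square. Suppose, to the contrary, that $x\in\Gamma_t$ lies in one. Let $\gamma$ be a loop witnessing $E_j(z_S)$. Every path from $B$ to $x$ meets $\gamma$ and afterwards crosses the inner annulus. By Lemma~\ref{lem:sweep}, $\inf_\gamma u$ is finite, and so
\[
u(x)>\inf_\gamma u+\len(\gamma;D)\ge\sup_\gamma u\ge t .
\]
This contradicts $u(x)\le t$.

Now apply Proposition~\ref{prop:cover}(a) to the field $-h$ and to the cover $\cD_n(\Gamma_t)\subset\mathcal U_n$. Together with \eqref{eq:interval}, it gives for large $n$ and all $t\in(0,T)$ that
\[
c_*\le\sum_{S\in\mathcal U_n}r^{q(s)-\eta}e^{-s\,h(S)}\,1_{\{t\in I(S)\}} .
\]
Integrate over $t$. The factors $e^{\pm s\,h(S)}$ cancel, and we get
\[
c_*T\le r^{2q(s)-2\eta}\,|\mathcal U_n|\le r^{2q(s)-2\eta-2+c}.
\]
Letting $n\to\infty$ and then $\eta\to0$ gives $q(s)\le1-c/2$.
\end{proof}

Part (c) rests on the fact that a geodesic spends little time in a small square. A statement of this kind appears in \cite{Pfe}; we prove the form that we need.

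\begin{proof}[Proof of Proposition~\ref{prop:q}(c)]
Let $P$ be a non-constant $D^\xi_h$-geodesic, and let $P'$ be a non-trivial segment of $P$ which avoids its endpoints. Let $E_j(z)$ now be the event that the distance around $A_j(z)$ is at most $\Lambda$ times the distance across it. Choose $\Lambda=\Lambda(\xi)$ so that this event has probability at least $p_0$. Let $n=2J+2$ and $r=2^{-n}$. By Lemma~\ref{lem:annuli}(b) and Borel--Cantelli, almost surely for large $J$ and every $S\in\cD_n(P')$, at least $J/2$ of the events $E_1(z_S),\dots,E_J(z_S)$ occur.

Let $\ell_j$ be the length of $P$ between its first and last visits to $\overline B(z_S,2\cdot4^{-j})$. There is $j_0$, independent of $S$, such that this disk contains no endpoint of $P$ when $j_0\le j\le J$. For $j_0\le j<J$, the length $\ell_{j+1}$ is at most the distance around $A_j(z_S)$, because $P$ is a geodesic. Also, $\ell_j-\ell_{j+1}$ is at least the distance across $A_j(z_S)$. So $\ell_{j+1}\le\frac{\Lambda}{1+\Lambda}\ell_j$ on $E_j(z_S)$.

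Since $\ell_J\ge D^\xi_h(S,\partial(3S))$, Lemma~\ref{lem:squares}(a) now gives $w_\xi(S)\le r^{c}$ for all $S\in\cD_n(P')$ and large $n$, with $c=c(\xi)>0$. For fixed $s\ge\xi$, Proposition~\ref{prop:cover}(a) and \eqref{eq:length} yield
\[
c_*r^\eta\le\sum_{S\in\cD_n(P')}w_s(S)=r^{q(s)-sQ(\xi)}\sum_{S\in\cD_n(P')}w_\xi(S)^{s/\xi}\le Cr^{q(s)-sQ(\xi)+c(s/\xi-1)-\eta}.
\]
Let $n\to\infty$ and then $\eta\to0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:q}(b)}\label{sec:small}
Since $q>0$, we may assume that $s$ is small. Set
\[
\theta=s^{2/3},\qquad N=\lceil s^{-2/3}\rceil,\qquad R=2^N,
\]
and let $M,G$ be as in \eqref{eq:gauss} with $V=\overline B(0,4)$. A \emph{chain} is a sequence $x_0,\dots,x_b$ in $\overline B(0,2)$ such that
\[
b\ge R,\qquad |x_{i+1}-x_i|=1/R\ \text{ for all }i,\qquad |x_b-x_0|\ge1-1/R .
\]
The following variable weighs what a chain gains from the field against its extra length:
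\[
Y=sG+\sup_{\text{chains}}\Big\{-\frac sb\sum_{i<b}\phi_N(x_i)-\log\frac bR\Big\}.
\]

\begin{lemma}\label{lem:Y}
There is an absolute constant $c_1>0$ such that $\E\exp(c_1\theta^{-2}Y)\le e^{CN}$ for all small $s$.
\end{lemma}

We first deduce the proposition, using a hierarchical subdivision in the spirit of \cite{AB}. By Lemma~\ref{lem:tail}, there is a path $P$ of finite $D^s_h$-length which starts on the unit circle and stops when it is first at distance $1$ from its start. This is the \emph{piece} of generation $0$.

Cut each piece of generation $j$ into consecutive subpaths, each stopped when it is first at distance $R^{-j-1}$ from its own start, and discard the incomplete remainder. These subpaths are the \emph{children} of the piece, and they have generation $j+1$. The last child ends less than $R^{-j-1}$ from the end of its parent. So the number $b$ of children satisfies $b+1>R$, that is, $b\ge R$. Let $y$ be a point of $R^{-j}\mathbb Z^2$ nearest to the start of the parent. Then the map $x\mapsto R^j(x-y)$ sends the endpoints of the children to a chain.

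Let $Y_j(y)$ be the variable $Y$ for the field $\phi_{jN,(j+1)N}(y+R^{-j}\cdot)$. For deterministic points $y_0,\dots,y_{J-1}$, the variables $Y_j(y_j)$ are independent copies of $Y$. There are at most $(CR^2)^J\le e^{CNJ}$ sequences with
\[
y_j\in R^{-j}\mathbb Z^2,\qquad |y_0|\le2,\qquad |y_{j+1}-y_j|\le3R^{-j}.
\]
By Lemma~\ref{lem:Y}, Markov's inequality and Borel--Cantelli, almost surely for large $J$ all these sequences satisfy
\begin{equation}\label{eq:sumY}
\sum_{j<J}Y_j(y_j)\le C\theta^2NJ .
\end{equation}

Now fix the field, and descend the tree of pieces by choosing a uniformly random child at each step. Write $\langle\cdot\rangle$ for the average over these choices. For the piece chosen in generation $j$, let $z_j$ be its start, $y_j$ its lattice point, and $b_j$ its number of children. The sequence $(y_j)$ is one of those just counted. Since $|z_J-z_{j+1}|\le R^{-j-1}$, conditioning on the piece of generation $j$ gives
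\[
\Big\langle\log\frac{b_j}R+s\,\phi_{jN,(j+1)N}(z_J)\Big\rangle\ge-\big\langle Y_j(y_j)\big\rangle .
\]
Let $I$ range over the pieces of generation $J$, and let $z_I$ be the start of $I$. By Jensen's inequality and \eqref{eq:sumY},
\[
R^{-J}\sum_Ie^{s\phi_{JN}(z_I)}=\Big\langle e^{s\phi_{JN}(z_J)}\prod_{j<J}\frac{b_j}R\Big\rangle\ge e^{-C\theta^2NJ}.
\]

On the other hand, $I$ joins $S$ to $\partial(3S)$, where $S\in\cD_{JN+2}$ contains $z_I$. The pieces occupy non-overlapping time intervals. So Lemma~\ref{lem:squares}(a) and (c) give, as $J\to\infty$,
\[
\len(P;D^s_h)\ge R^{-J(q(s)+o(1))}\sum_Ie^{s\phi_{JN}(z_I)}\ge R^{J(1-q(s)-C\theta^2-o(1))}.
\]
The left side is finite, so $1-q(s)\le C\theta^2=Cs^{4/3}$. \qed

\subsection{Proof of Lemma~\ref{lem:Y}}\label{sec:Y}
This estimate is a relative of the Leighton--Shor matching theorem \cite{LS}. Step~3 is an elementary version of Talagrand's proof of that theorem through ellipsoids \cite[Chapter~4]{Tal}.

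Let $\cF$ be the set of maps $f:[0,1]\to\overline B(0,4)$ such that
\[
|t-t'|/2\le|f(t)-f(t')|\le|t-t'|\qquad\text{for all }t,t'.
\]
Write $\|\cdot\|$ for the norm of $L^2[0,1]$, and set
\[
X(f)=-\int_0^1\phi_N(f(t))\,dt,\qquad \mathcal E(f)=\Big\|f'-\int_0^1f'\Big\|^2,\qquad Y'=\sup_{f\in\cF}\Big\{sX(f)-\frac{\mathcal E(f)}8\Big\}.
\]

\medskip\noindent\emph{Step 1: from chains to $\cF$.} We claim that
\begin{equation}\label{eq:Y}
Y\le2sG+1/R+\max\{Y',Y''\},\qquad\text{where } Y''=sM\,1_{\{sM>1/24\}}.
\end{equation}
Take a chain and write $L=b/R=1+\varepsilon$. Its \emph{value}, meaning the expression in braces in the definition of $Y$, is at most $sM-\log L$. So we may assume that $sM\le1/24$ and $\varepsilon\le1$.

Let $f_0:[0,L]\to\C$ be the unit-speed polygon through the chain. Choose coordinates in which $x_b-x_0$ is a positive real number, and put $\bar\varepsilon=\varepsilon+1/R$. Then
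\[
\int_0^L|f_0'-1|^2=2\int_0^L(1-\operatorname{Re}f_0')\le2\bar\varepsilon .
\]
Let $v(t)=2\operatorname{Re}(f_0(t)-x_0)-t$, and let $\Omega$ be the set of times at which $v$ equals its running maximum. Since $v'\le1$ and the running maximum grows only on $\Omega$, we have $|\Omega|\ge v(L)\ge L-2\bar\varepsilon$.

Let $f$ agree with $f_0$ on $\Omega$, be affine on each gap of $\Omega$, and have derivative $1$ after $\max\Omega$. The function $v$ takes equal values at the two ends of a gap. Hence $\operatorname{Re}f'\ge1/2$ and $|f'|\le1$ almost everywhere, so the restriction of $f$ to $[0,1]$ lies in $\cF$. By Jensen's inequality on the gaps, $\mathcal E(f)\le\int_0^L|f'-1|^2\le2\bar\varepsilon$.

The average of $\phi_N$ over the chain is within $G$ of $L^{-1}\int_0^L\phi_N(f_0)$. The latter is within $2M\varepsilon+4M\bar\varepsilon\le6M\bar\varepsilon$ of $-X(f)$. Using $\log(1+\varepsilon)\ge\varepsilon/2$, we see that the value of the chain is at most
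\[
sX(f)+sG+\frac{\bar\varepsilon}4-\frac{\bar\varepsilon}2+\frac1R\ \le\ Y'+sG+\frac1R .
\]
This proves \eqref{eq:Y}.

\medskip\noindent\emph{Step 2: variances.} For $f,\tilde f\in\cF$ and $\delta=\|f-\tilde f\|$, we claim that
\begin{equation}\label{eq:var}
\E X(f)^2\le C,\qquad \E\big(X(f)-X(\tilde f)\big)^2\le C\min\{\delta,\,2^N\delta^2\}.
\end{equation}
For $r\in[2^{-N},1]$, let
\[
F_r(t,y)=r^{-1}\Big[\chi\Big(\frac{f(t)-y}r\Big)-\chi\Big(\frac{\tilde f(t)-y}r\Big)\Big].
\]
For fixed $y$, this vanishes outside a set of times of measure at most $8r$. By Cauchy--Schwarz,
\[
\int_\C\Big(\int_0^1F_r\,dt\Big)^2dy\le8r\int_0^1\!\!\int_\C F_r^2\,dy\,dt\le Cr\min\{1,\delta^2/r^2\}.
\]
Integrating against $dr/r$ gives the second bound in \eqref{eq:var}. The first follows in the same way, with the term involving $\tilde f$ omitted.

\medskip\noindent\emph{Step 3: chaining.} Expand $f'=\int_0^1f'+\sum_{i\ge0}d_i$ in the Haar basis, where $d_i$ collects the $2^i$ terms of level $i$. Then $\mathcal E(f)=\sum_i\|d_i\|^2\le1$. Accordingly $f=\sum_{i\ge-1}g_i$, where $g_{-1}$ is affine and $g_i(t)=\int_0^td_i$ for $i\ge0$. Each $g_i$ lies in a fixed real vector space of dimension at most $2^{i+3}$, and $\|g_i\|\le2^{-i}\|d_i\|$ for $i\ge0$.

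For a vector $\mathbf k=(k_0,\dots,k_{N-1})$ of positive integers, let
\[
\cF_{\mathbf k}=\big\{f\in\cF:\ (k_i-1)\theta\le\|d_i\|<k_i\theta\ \text{ for }0\le i<N\big\}.
\]
We consider only non-empty classes. Put $a_{-1}=3$, $a_i=k_i\theta$ for $0\le i<N$, and $a_i=1$ for $i\ge N$. Then all $a_i\le3$, and $\|g_i\|\le2^{-i}a_i$ on $\cF_{\mathbf k}$.

Fix $j\ge0$. For each $i\le j$, approximate $g_i$ to within $4^{-(j-i)}2^{-i}a_i$ by a point of a net of cardinality at most $(3\cdot4^{j-i})^{2^{i+3}}$. Discard the terms with $i>j$. In this way $\cF_{\mathbf k}$ is covered by $\exp(C2^j)$ sets whose $L^2$-diameter is at most
\[
\rho_j=2\cdot2^{-j}\sum_{i\ge-1}2^{-|i-j|}a_i\ \le\ C2^{-j}.
\]
Dudley's entropy bound and \eqref{eq:var} now give
\begin{align}
\E\sup_{\cF_{\mathbf k}}X&\le C+C\sum_{j<N}2^{j/2}\rho_j^{1/2}+C\sum_{j\ge N}2^{j/2}2^{N/2}\rho_j\notag\\
&\le C+C\sum_{0\le j<N}\ \sum_{i\ge-1}2^{-|i-j|/2}a_i^{1/2}\ \le\ C+C\sqrt\theta\sum_{i=0}^{N-1}k_i .\label{eq:dudley}
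\end{align}

\medskip\noindent\emph{Step 4: exponential moments.} Let $c_1=10^{-4}$ and $\tau=c_1\theta^{-2}$. Then
\[
\tau s=c_1s^{-1/3}\le\sqrt N,\qquad \tau s\sqrt\theta=c_1,
\]
and $\tau/R\le1$ for small $s$. By \eqref{eq:Y} and Cauchy--Schwarz, it suffices to bound each of $\E e^{4\tau sG}$, $\E e^{2\tau Y''}$ and $\E e^{2\tau Y'}$ by $e^{CN}$.

The first bound follows from \eqref{eq:gauss}. For the second, let $s$ be small and $x\ge1/(24s)$. Then \eqref{eq:gauss} and $N\le2s^{-2/3}$ give
\[
\P[M>x]\le2e^{-x^2/(8N)}\le2e^{-xs^{-1/3}/384}\le2e^{-4\tau sx},
\]
so $\E e^{2\tau Y''}\le C$. For the third, note that $\mathcal E\ge\theta^2\sum_i(k_i-1)^2$ on $\cF_{\mathbf k}$. Gaussian concentration, \eqref{eq:var} and \eqref{eq:dudley} give
\begin{align*}
\E e^{2\tau Y'}&\le\sum_{\mathbf k}\exp\Big(2\tau s\,\E\sup_{\cF_{\mathbf k}}X+C\tau^2s^2-\frac{c_1}4\sum_i(k_i-1)^2\Big)\\
&\le e^{CN}\Big(\sum_{k\ge1}e^{Ck-c_1(k-1)^2/4}\Big)^N\le e^{CN}.
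\end{align*}
This completes the proof. \qed

\section{Construction of optimal paths}\label{sec:path}

We first show how Proposition~\ref{prop:path} implies sharpness.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $d=\Delta(\xi,m)$. Theorem~\ref{thm:lower} shows that $d\ge1$, and applying it to a geodesic shows that $d\le2$. With $c(\xi)$ from Proposition~\ref{prop:q}(c), let $\kappa=\min\{1,\,m\xi c(\xi)\}$. Define
\[
p(s)=sQ(\xi)+\begin{cases}d\,\big(1-s/(m\xi)\big),&0\le s\le m\xi,\\[2pt] \kappa\,\big(1-s/(m\xi)\big),&m\xi\le s\le2m\xi.\end{cases}
\]
This function is convex because $\kappa\le d$. We have $p(0)=d\ge q(0)$. On $(0,\xi)$ we have $p\ge q$ by the definition of $d$, and on $[\xi,2m\xi]$ we have $p\ge q$ by Proposition~\ref{prop:q}(c).

Let $P$ be the path from Proposition~\ref{prop:path}. Taking $s=0$, $m\xi$ and $2m\xi$ gives
\begin{equation}\label{eq:three}
|\cD_n(P)|\le2^{dn+o(n)},\qquad\sum_{S\in\cD_n(P)}w_\xi(S)^m\le2^{o(n)},\qquad\sum_{S\in\cD_n(P)}w_\xi(S)^{2m}\le2^{-\kappa n+o(n)}.
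\end{equation}
In particular, the Euclidean upper box dimension of $P$ is at most $d$. It remains to show that its upper box dimension for $D^\xi_h$ is at most $m$, since Theorem~\ref{thm:lower} then gives $\dimH P\ge d$.

Let $\kappa'=\kappa/(4m)$, fix $0<\eta<\kappa'/2$, and put $v(S)=r_S^{-2\eta}w_\xi(S)$. By \eqref{eq:three}, there is $n_*$ such that, for $n\ge n_*$, Lemma~\ref{lem:squares} applies to all squares of $\cD_n(P)$ and
\begin{equation}\label{eq:v}
\max_{S\in\cD_n(P)}v(S)\le2^{-\kappa'n},\qquad\sum_{S\in\cD_n(P)}v(S)^m\le2^{3m\eta n}.
\end{equation}
Let $\Xi(S)$ be the union of the crossings of the two arms of $S$ given by Lemma~\ref{lem:squares}(b). These crossings intersect, so $\Xi(S)$ has $D^\xi_h$-diameter at most $2r_S^\eta v(S)$. If $S'$ is one of the four dyadic quarters of $S$, then the horizontal crossing for $S'$ meets the vertical crossing for $S$. Thus $\Xi(S')\cap\Xi(S)\ne\emptyset$.

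Let $\delta\in(0,1)$. For $x\in P$, choose nested squares $S_n\in\cD_n$ containing $x$. Let $n(x)$ be the least $n\ge n_*$ such that $v(S_k)\le\delta$ for all $k\ge n$. The sets $\Xi(S_k)$ converge to $x$, and consecutive ones intersect. By lower semicontinuity,
\[
D^\xi_h(x,y)\le\sum_{k\ge n(x)}2\cdot2^{-k\eta}\delta\le C\delta\qquad\text{for all }y\in\Xi(S_{n(x)}).
\]
So $N(P,C\delta)$ is at most the number of squares which occur as $S_{n(x)}$. Such a square either belongs to $\cD_{n_*}(P)$, or is a quarter of a square $S\in\cD_n(P)$ with $n\ge n_*$ and $v(S)>\delta$. By \eqref{eq:v},
\[
N(P,C\delta)\le|\cD_{n_*}(P)|+4\delta^{-m}\sum_{n\ge0:\ 2^{-\kappa'n}>\delta}2^{3m\eta n}\le C\delta^{-m-3m\eta/\kappa'} .
\]
Since $\eta$ can be taken arbitrarily small, the proof is complete.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:path}}
Let $S\in\cD_n$ and $N\ge1$. An \emph{$N$-cross} of $S$ is the union of two edge-connected subsets of $\cD_{n+N}$, one in each arm of $S$, each of which touches both short sides of its arm. A horizontal and a vertical edge-connected crossing of the same square have a small square in common. So an $N$-cross is edge-connected. For the same reason, $N$-crosses of two squares which are equal or share an edge have a small square in common.

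For $S'\in\cD_{n+N}$, let $\psi_n(S')$ be the supremum of $\phi_{n,n+N}$ over $\overline B(z_{S'},6r_{S'})$. Define
\[
Z_N(S,s)=\min_{\mathcal X}\sum_{S'\in\mathcal X}e^{s\psi_n(S')},\qquad M_N(S)=\sup_{\overline B(z_S,6r_S)}|\phi_{n,n+N}|,
\]
where the minimum is over the $N$-crosses $\mathcal X$ of $S$. Every square $S'$ of a cross satisfies $|z_{S'}-z_S|\le3r_S$, and hence $|\psi_n(S')|\le M_N(S)$. The joint law of $Z_N(S,\cdot)$ and $M_N(S)$ does not depend on $S$. We omit $S$ from the notation when $S=[0,1]^2$.

\begin{lemma}\label{lem:step}
There are $N_0$ and positive numbers $\varepsilon_N\to0$ such that, for all $N\ge N_0$ and $s\in[0,\sigma]$,
\[
\E\Big[Z_N(s)\exp\Big(\frac{M_N^2}{2N^{3/2}}\Big)\Big]\le2^{N(p(s)+\varepsilon_N)}.
\]
\end{lemma}

We postpone the proof of this lemma to the end of the section. Set
\[
N_j=N_0+j,\qquad n_0=0,\qquad n_j=n_{j-1}+N_j,\qquad T_j=N_j^{3/2}.
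\]
Then $N_j=O(\sqrt{n_j})$ and $T_j=o(n_j)$. For $x\in\mathbb R$, define
\[
U_j(x)=\max_{0\le s\le\sigma}\Big\{sx-n_j\,p(s)\log2-\frac{T_j}2s^2\Big\}.
\]
As $p$ is convex, the expression in braces is strongly concave in $s$. It has a unique maximizer $s=s_j(x)$, and its value at any $s'$ is at most $U_j(x)-T_j(s'-s)^2/2$. It follows that
\[
U_j(x+y)\le U_j(x)+sy+\frac{y^2}{2T_j}.
\]
Using the same $s$ in the definition of $U_{j-1}(x)$, together with $T_{j-1}\le T_j$, we obtain for all $x,y\in\mathbb R$ that
\begin{equation}\label{eq:U}
U_j(x+y)\le U_{j-1}(x)+sy-N_j\,p(s)\log2+\frac{y^2}{2T_j},\qquad s=s_j(x).
\end{equation}

\medskip\noindent\emph{The construction.} We build finite lists $\mathcal L_j$ of squares of $\cD_{n_j}$, in which consecutive entries are equal or share an edge. Each entry $S$ carries a real label $H(S)$. Repeated squares are treated as separate entries. Let $\mathcal L_0$ be a row of $20$ unit squares, all with label $0$.

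Suppose that $\mathcal L_{j-1}=(S_1,\dots,S_k)$ is given. For each $i$, let $\mathcal X_i$ be an $N_j$-cross of $S_i$ which attains the minimum in
\[
Z_{N_j}\big(S_i,\ s_j(H(S_i))\big).
\]
Choose $S_0'\in\mathcal X_1$, $S_k'\in\mathcal X_k$, and $S_i'\in\mathcal X_i\cap\mathcal X_{i+1}$ for $1\le i<k$. To form $\mathcal L_j$, replace each $S_i$ by a self-avoiding walk of edge-adjacent squares in $\mathcal X_i$ from $S'_{i-1}$ to $S_i'$. The entries $S'$ of this walk are the \emph{children} of $S_i$, and they receive the labels
\[
H(S')=H(S_i)+\psi_{n_{j-1}}(S').
\]
All choices are made by a fixed deterministic rule. So $\mathcal L_j$ and its labels are measurable with respect to $\mathcal G_j=\sigma(\phi_{n_{i-1},n_i}:1\le i\le j)$.

Divide $[0,1]$ into equal intervals, one for each entry of $\mathcal L_0$. Then repeatedly divide the interval of each entry equally among its children, in order. Let $S_j(t)$ be the entry of $\mathcal L_j$ whose interval contains $t$, and let $P_j(t)$ be its center. We have $|P_{j+1}-P_j|\le3\cdot2^{-n_j}$, and the jumps of $P_j$ are at most $2^{-n_j}$. Hence $P_j$ converges uniformly to a continuous path $P$, and $|P-P_j|\le6\cdot2^{-n_j}$. In particular $|P(1)-P(0)|\ge19-12>0$. By the definition of $\psi$,
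\begin{equation}\label{eq:label}
\phi_{n_j}(P(t))\le H(S_j(t))\qquad\text{for all $j$ and $t$}.
\end{equation}

\medskip\noindent\emph{The estimate.} Let $\Sigma_j=\sum_{S\in\mathcal L_j}e^{U_j(H(S))}$. Fix an entry $S$ of $\mathcal L_{j-1}$, and put $s=s_j(H(S))$. By \eqref{eq:U}, the children of $S$ contribute at most
\[
e^{U_{j-1}(H(S))}\;2^{-N_jp(s)}\,Z_{N_j}(S,s)\,\exp\Big(\frac{M_{N_j}(S)^2}{2T_j}\Big)
\]
to $\Sigma_j$. Both $S$ and $s$ are $\mathcal G_{j-1}$-measurable, while $\phi_{n_{j-1},n_j}$ is independent of $\mathcal G_{j-1}$. So Lemma~\ref{lem:step} gives
\[
\E[\Sigma_j\mid\mathcal G_{j-1}]\le2^{N_j\varepsilon_{N_j}}\,\Sigma_{j-1}.
\]
Therefore $\E\Sigma_j\le2^{o(n_j)}$. By Markov's inequality and Borel--Cantelli, almost surely $\Sigma_j\le2^{o(n_j)}$. Since $T_j=o(n_j)$, the definition of $U_j$ now yields, for all $s\in[0,\sigma]$ simultaneously,
\begin{equation}\label{eq:list}
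\sum_{S\in\mathcal L_j}e^{sH(S)}\le2^{n_jp(s)}e^{T_j\sigma^2/2}\,\Sigma_j\le2^{n_j(p(s)+o(1))}.
\end{equation}

Finally, let $n_j\le n<n_{j+1}$, so that $n-n_j=O(\sqrt n)$. For each $S\in\cD_n(P)$, choose $t$ with $P(t)\in S$ and assign $S$ to the entry $S_j(t)$. By Lemma~\ref{lem:squares}(c) and \eqref{eq:label}, we have $h(S)\le H(S_j(t))+o(n)$, uniformly in $S$. At most $C4^{n-n_j}=2^{o(n)}$ squares are assigned to any one entry. So \eqref{eq:list} gives the proposition. \qed

\begin{proof}[Proof of Lemma~\ref{lem:step}]
We first show that, for each fixed $s\in[0,\sigma]$,
\begin{equation}\label{eq:L4}
\|Z_N(s)\|_{L^4}\le2^{N(q(s)+o(1))}.
\end{equation}
A straight cross gives $Z_N(s)\le10\cdot2^Ne^{sM_N}$, which settles the case $s=0$.

Let $s,\eta>0$. Consider the event that Lemma~\ref{lem:squares} holds for $n=N$ and $V=B(0,10)$, and that both arms of $[0,1]^2$ have crossings of $D^s_h$-length at most $2^{\eta N}$. By Lemmas~\ref{lem:tail} and~\ref{lem:squares}, its complement has probability $O(2^{-aN})$ for every $a$. In each arm, take the squares of $\cD_N$ which lie in that arm and meet its crossing. Together they form an $N$-cross. So on this event, \eqref{eq:length} and Lemma~\ref{lem:squares}(c) give
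\[
Z_N(s)\le32\,e^{s\eta N}\,2^{N(q(s)+2\eta)}.
\]
On the complement we use the straight cross. By Cauchy--Schwarz and \eqref{eq:gauss}, its contribution to $\E Z_N(s)^4$ tends to zero. This proves \eqref{eq:L4}.

Now fix $\varepsilon\in(0,1)$ and a finite $\varepsilon$-net of $[0,\sigma]$. Given $s$, let $s'$ be a point of the net with $|s-s'|\le\varepsilon$. Then $Z_N(s)\le Z_N(s')e^{\varepsilon M_N}$. By Hölder's inequality, the expectation in the lemma is at most
\[
\|Z_N(s')\|_{L^4}\ \big\|e^{\varepsilon M_N}\big\|_{L^4}\ \big\|e^{M_N^2/(2N^{3/2})}\big\|_{L^2}.
\]
By \eqref{eq:gauss}, for large $N$ the second factor is at most $e^{C\varepsilon N+o(N)}$ and the third is $e^{O(\sqrt N)}$. By \eqref{eq:L4} and $q\le p$, the first is at most $2^{N(p(s')+o(1))}$. Since $p$ is uniformly continuous and $\varepsilon$ is arbitrary, the lemma follows.
\end{proof}

\end{document}
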